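# Lifetime and decay of metastable states in the Becker–Döring equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the density-conserving Becker–Döring equations with coefficients $a_l=l^\alpha$ and $b_l=a_l(z_s+ql^{-\gamma})$, where $\alpha+\gamma\le 1$. The density exceeds its saturation value by a small amount $\delta$. Penrose proved in 1989 that suitably prepared solutions stay supersaturated for longer than any power of $1/\delta$. We determine the lifetime of this state up to a factor $1+o(1)$, for a class of initial data that includes a gas of monomers. To exponential order the lifetime is $J^{-(1-\alpha)/(2-\alpha)}$, where $J$ is the classical nucleation rate. We also obtain the limiting decay curve of the supersaturation, and the number and size distribution of the droplets. The proof shows that the small clusters act on the large ones through a transport term, whose speed is a non-local functional of the large clusters.

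## 1 Introduction

### 1.1 Aim of the paper

This paper concerns the decay of a slightly supersaturated vapour, as described by the Becker–Döring equations [2, 3]:

$$
\dot c_l=j_{l-1}-j_l\quad(l\ge2),\qquad \dot c_1=-j_1-\sum_{l\ge1}j_l,\qquad j_l=a_lc_1c_l-b_{l+1}c_{l+1}. \tag{1.1}
$$

Here $c_l(t)$ is the concentration of clusters made of $l$ monomers. The density $\rho=\sum_l lc_l$ is conserved. We take the usual coefficients

$$
a_l=l^\alpha,\qquad b_l=a_lw_l,\qquad w_l=z_s+ql^{-\gamma}, \tag{1.2}
$$

with $z_s,q>0$ and

$$
0<\gamma<1,\qquad 0\le\alpha\le1-\gamma. \tag{1.3}
$$

The last inequality says that the attachment rate grows no faster than the surface $l^{1-\gamma}$ of a cluster. It holds for diffusion-limited and interface-limited growth. In three dimensions these correspond to $(\alpha,\gamma)=(\frac13,\frac13)$ and $(\frac23,\frac13)$, and in two dimensions to $(0,\frac12)$ and $(\frac12,\frac12)$.

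The equilibria of (1.1) are $c_l=Q_l\zeta^l$ with $0\le\zeta\le z_s$, where $Q_1=1$ and $Q_{l+1}=a_lQ_l/b_{l+1}$. Their density is at most $\rho_s=\sum_l lQ_lz_s^l<\infty$. If $\rho=\rho_s+\delta$ with $\delta>0$, then $c_1(t)\to z_s$ and the excess density moves to ever larger clusters [1, 2].

For small $\delta$ this transfer starts very late. Penrose [18] constructed solutions for which $c_1$ stays above $z_s$ for longer than any power of $1/\delta$. The reason is that at monomer concentration $\zeta>z_s$ large clusters appear at the rate

$$
J(\zeta)=\Big(\sum_{l\ge1}\frac1{a_lQ_l\zeta^{l+1}}\Big)^{-1}, \tag{1.4}
$$

which is exponentially small as $\zeta\downarrow z_s$.

Penrose's theorem is a lower bound, for initial data built from the metastable state itself. It leaves open whether other data reach that state, how long it lasts, and how it ends. These questions were studied numerically in [5], and Farjoun and Neu [9, 10] described the decay by formal asymptotics. To our knowledge, there is no rigorous answer to them, nor any quantitative upper bound for the lifetime.

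Our scheme resembles the one used by Cristian, Ferreira, Franco and Velázquez [7] for coagulation equations with injection (see also [11]). They separate an inner region of small clusters from an outer region of large ones, with almost no clusters in between. The inner region is quasi-stationary and is determined by one moment of the outer distribution. The outer region feels it only through a transport term, whose coefficient is fixed by a mass balance. In [7] this reduction is formal. We prove a similar one for (1.1), on exponentially long time intervals, and obtain the following.

- Every solution with sufficiently localized initial data reaches the same metastable state, within a time that is polynomial in $1/\delta$.
- All but a vanishing fraction of the droplets form on a time scale $T_0$. During this stage the supersaturation hardly changes.
- The supersaturation decays on a longer, explicit time scale $T$, along a curve that depends only on $\alpha$. On this scale the droplets are asymptotically of equal size.

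For example, $T=J^{-2/5+o(1)}$ when $\alpha=\frac13$, and $T=J^{-1/4+o(1)}$ when $\alpha=\frac23$.

The two stages and their limit equations were predicted in [9, 10] for diffusion-limited growth. Our contribution is the proof. A related limit model with injection and removal was derived formally in [17].

Transport approximations of cluster growth go back to Lifshitz and Slyozov [14]. For (1.1) they have been justified after a rescaling of the coefficients [6, 8, 13], and in the coarsening regime that follows the metastable one [15, 16]. These results do not cover the crossing of an exponentially high barrier. The linear problem with constant $c_1$ is treated in [12, 18].

Two of our tools have known origins. The use of the free energy dissipation to control the small clusters comes from [15, 19]. Counting transitions with a hitting probability is standard in the potential theory of metastability [4].

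### 1.2 Notation and plan of the paper

All limits, and the symbols $o(\cdot)$ and $\sim$, refer to $\delta\downarrow0$ unless stated otherwise. All estimates are meant for small $\delta$. We write $O(\delta^\infty)$ for a quantity that is $O(\delta^k)$ for every $k$. The letters $C$ and $\beta$ stand for large and small positive constants that do not depend on $\delta$. We set

$$
\pi_l(\zeta)=a_lQ_l\zeta^l=\zeta\prod_{k=2}^l\frac{\zeta}{w_k},\qquad \mu_l(\zeta)=\frac1{\zeta\pi_l(\zeta)},
$$

so that $J(\zeta)=1/\sum_l\mu_l(\zeta)$ and $\zeta\mu_l(\zeta)=w_l\mu_{l-1}(\zeta)$.

Section 2 derives the time scales formally. Section 3 states the results, and Section 4 outlines the proofs. Section 5 treats the small clusters. Section 6 treats the large ones and proves the theorems.

## 2 Asymptotic description of the decay

This section is heuristic, and the proofs do not use it.

Suppose that the small clusters are in equilibrium with the monomers, $c_l\approx Q_lc_1^l$. Their density is then about $\rho_s+\chi(c_1-z_s)$, where

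$$
\chi=\sum_{l\ge1}l^2Q_lz_s^{l-1}.
$$

For very large $l$ we have $j_l\approx(c_1-z_s)l^\alpha c_l$. By conservation of density, the distribution $f(t,x)$ of the large clusters should therefore solve

$$
\partial_tf+\frac1\chi\Big(\delta-\int_0^\infty x'f(t,x')\,dx'\Big)\partial_x(x^\alpha f)=0, \tag{2.1}
$$

with the influx $J(c_1)$ at $x=0$.

### 2.1 The nucleation stage

At first $c_1-z_s=\varepsilon\approx\delta/\chi$. A droplet of age $t$ has size $(\varepsilon t/p)^p$, where $p=1/(1-\alpha)$.

The rate $J(c_1)$ is very sensitive to $c_1$. Lowering $c_1$ by $\varepsilon\phi/\Gamma$ multiplies it by $e^{-\phi}$, where $\Gamma$ is a large number comparable to $\log(1/J)$. Nucleation thus stops once the droplets hold a density of order $\delta/\Gamma$. This happens at the time $T_0$ given by $JT_0(\varepsilon T_0/p)^p=\delta/\Gamma$. In the variable $\tau=t/T_0$, the mass balance becomes

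$$
\phi(\tau)=\int_0^\tau(\tau-s)^pe^{-\phi(s)}\,ds. \tag{2.2}
$$

### 2.2 The growth stage

For $t\gg T_0$ the number of droplets is constant, and they have nearly the same age. Hence $f$ is close to a Dirac mass. If $\delta y^p$ is the density of the droplets, then in a suitable time unit (2.1) reduces to

$$
y'=1-y^p,\qquad y(0)=0. \tag{2.3}
$$

## 3 Setting and main results

Assume (1.2) and (1.3). The free energy and its dissipation are

$$
H(c)=\sum_{l\ge1}\Big(c_l\log\frac{c_l}{Q_lz_s^l}-c_l+Q_lz_s^l\Big),\qquad D(c)=\sum_{l\ge1}j_l\log\frac{a_lc_1c_l}{b_{l+1}c_{l+1}}.
$$

All terms in both sums are non-negative. We use the following known facts about (1.1), and no others.

**Proposition 3.1** ([1, 2, 13]). *For non-negative initial data of density $\rho\in(0,\infty)$, system (1.1) has a unique global non-negative solution with bounded density. It conserves the density, is positive for $t>0$, and satisfies*

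$$
H(c(t))+\int_0^tD(c(s))\,ds=H(c(0)).
$$

*If $\rho=\rho_s$, then $c_l(t)\to Q_lz_s^l$ as $t\to\infty$, for every $l$.*

From now on $\rho=\rho_s+\delta$. Define

$$
L=\Big\lfloor\frac12\Big(\frac{q\chi}{\delta}\Big)^{1/\gamma}\Big\rfloor,\qquad R(\zeta)=\sum_{l\le L}lQ_l\zeta^l .
$$

The *metastable monomer concentration* is the number $z>z_s$ with $R(z)=\rho$. We put

$$
\varepsilon=z-z_s,\qquad l_*=\Big(\frac q\varepsilon\Big)^{1/\gamma},\qquad \Gamma=\frac{\varepsilon l_*}{z_s}=\frac{q\,l_*^{1-\gamma}}{z_s},\qquad J=J(z),\qquad p=\frac1{1-\alpha}.
$$

The number $l_*$ is the critical size, and we call clusters of size at least $2l_*$ *droplets*. Lemma 5.1 shows that $\varepsilon\sim\delta/\chi$.

**Definition 3.2.** A family of non-negative initial data, indexed by $\delta$, is *admissible* if there is a constant $A$, independent of $\delta$, such that

$$
\sum_l lc_l(0)=\rho_s+\delta,\qquad c_l(0)\le A\,Q_lz_s^l\,(z/z_s)^{\min\{l,l_*\}}\quad\text{for all }l. \tag{3.1}
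$$

Examples are pure monomers, data with a uniform exponential tail, and the saturated equilibrium with extra monomers. Data that follow $Q_lz^l$ up to the critical size are allowed as well.

Equation (2.2) has a unique continuous solution $\phi\ge0$ on $[0,\infty)$, by Picard iteration. Set

$$
n(\tau)=\int_0^\tau e^{-\phi(s)}\,ds,\qquad I=n(\infty).
$$

Then $I<\infty$, because $\phi(\tau)\ge n(1)(\tau-1)^p$ for $\tau\ge1$. The solution $y$ of (2.3) increases to $1$. The scales of the problem are

$$
t_1=L^{60},\qquad T_0=\Big[\frac{\delta}{\Gamma J}\Big(\frac p\varepsilon\Big)^p\Big]^{\frac1{p+1}},\qquad T=\Big(\frac\Gamma I\Big)^{1/p}T_0,\qquad N_*=JT_0 .
$$

They satisfy

$$
N_*\Big(\frac{\varepsilon T_0}p\Big)^p=\frac\delta\Gamma,\qquad IN_*\Big(\frac{\varepsilon T}p\Big)^p=\delta. \tag{3.2}
$$

**Theorem 3.3** (Lifetime and decay). *Assume (1.2) and (1.3), and let $c$ solve (1.1) with admissible initial data. Then, as $\delta\downarrow0$,*

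$$
\sup_{t\ge t_1}\left|\frac{c_1(t)-z_s}{\varepsilon}-\Big(1-y(t/T)^p\Big)\right|\to0. \tag{3.3}
$$

*The lifetime $T$ satisfies*

$$
\log T\sim\frac{1-\alpha}{2-\alpha}\log\frac1J\sim\frac{1-\alpha}{2-\alpha}\,\frac{\gamma}{1-\gamma}\,\frac{q^{1/\gamma}}{z_s}\Big(\frac\chi\delta\Big)^{\frac{1-\gamma}\gamma}. \tag{3.4}
$$

*Moreover, with $X=\delta/(IN_*)$, for every $\tau>0$ and every bounded continuous $F$,*

$$
\frac1{IN_*}\sum_{l\ge2l_*}F(l/X)\,c_l(\tau T)\to F\big(y(\tau)^p\big). \tag{3.5}
$$

**Theorem 3.4** (Nucleation stage). *Under the same assumptions, for every $\tau>0$ and every bounded continuous $F$,*

$$
\frac\Gamma\varepsilon\big(z-c_1(\tau T_0)\big)\to\phi(\tau), \tag{3.6}
$$

$$
\frac1{N_*}\sum_{l\ge2l_*}F\Big(\frac{p\,l^{1/p}}{\varepsilon T_0}\Big)c_l(\tau T_0)\to\int_0^\tau F(\xi)\,e^{-\phi(\tau-\xi)}\,d\xi. \tag{3.7}
$$

**Remark 3.5.** By (3.3), the first time after $t_1$ at which $c_1-z_s=\varepsilon/2$ is asymptotic to $T\int_0^{2^{-1/p}}(1-x^p)^{-1}dx$. It is the same for all admissible data. For $\alpha=0$ we have $I=\sqrt2$, and the decay curve is $e^{-t/T}$. For $\alpha=\frac12$ the curve is $\cosh^{-2}(t/T)$.

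**Remark 3.6.** The exponent in $t_1$ is not optimized. The condition $\alpha\le1-\gamma$ is needed in Proposition 5.5, and we make no claim when it fails. We do not study the later coarsening of the droplets.

## 4 Main ideas of the proofs

The main difficulty is the sensitivity of $J(c_1)$. A change of order $1/l_*$ in $c_1$ already alters the constant in $T$, and a brief overshoot of $c_1$ could in principle create most of the droplets. We therefore need to control $c_1$ to this accuracy, pointwise on an exponentially long time interval. The steps are as follows.

1. Conservation of density gives $(c_1-z)_+^2\le CD$. Overshoots are thus square integrable in time.
2. A power $\theta<1$ of the inverse equilibrium weight is a supersolution, up to an error quadratic in the overshoot. Hence clusters beyond size $L$ stay exponentially rare until long after the time $T$.
3. The inner region is then almost closed. Since $H$ is monotone, this region stays near the equilibrium that has its current density. So $c_1$ is determined by the density of the outer region.
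4. We count droplets with the probability that a cluster grows forever at a frozen monomer concentration $\zeta$. This count increases at rate at most $J(\zeta)$ when $c_1\le\zeta$, and at least $J(\zeta)$ when $c_1\ge\zeta$. No information on the solution near the critical size is required.
5. Droplets spend a negligible time at intermediate sizes, and then follow the characteristics of (2.1). Combining this with steps 3 and 4 gives (2.2), and afterwards (2.3).

## 5 The inner region

Throughout, $c$ is a solution with admissible data. We write

$$
m(t)=\sum_{l>L}lc_l(t),\qquad N(t)=\sum_{l\ge2l_*}c_l(t),\qquad \Phi(t)=\frac\Gamma\varepsilon\big(z-c_1(t)\big).
$$

### 5.1 Preliminary estimates

Since the density is bounded, $\sum_{l\ge k}|j_l|\le Ck^{\alpha-1}$. Hence $|\dot c_1|\le C$, and $\frac d{dt}\sum_{l\ge k}c_l=j_{k-1}$ for $k\ge2$. Summing by parts, we find for every sequence $\varphi$ with $\varphi_0=\varphi_1=0$ and bounded increments that

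$$
\frac d{dt}\sum_l\varphi_lc_l=\sum_l(\mathcal L\varphi)_l\,c_l,\qquad(\mathcal L\varphi)_l=a_l\big[c_1(\varphi_{l+1}-\varphi_l)-w_l(\varphi_l-\varphi_{l-1})\big]. \tag{5.1}
$$

As $l\to\infty$ we have $-\log(Q_lz_s^l)\sim\frac{q}{(1-\gamma)z_s}l^{1-\gamma}$. On the other hand, $\min\{l,l_*\}\log(z/z_s)\le\frac q{z_s}l^{1-\gamma}$. So (3.1) implies

$$
c_l(0)\le Ce^{-\beta l^{1-\gamma}}. \tag{5.2}
$$

The same asymptotics show that the $l$-th term of $H$ satisfies

$$
0\le c_l\log\frac{c_l}{Q_lz_s^l}-c_l+Q_lz_s^l\le Cl^{1-\gamma}c_l+Q_lz_s^l. \tag{5.3}
$$

In particular, on sets of bounded density $H$ is bounded, and it is continuous under componentwise convergence.

**Lemma 5.1.** *We have $\varepsilon\sim\delta/\chi$ and $L\sim l_*/2$. Moreover, $R'=\chi+o(1)$ uniformly on $[z_s,z]$. For $l\le L$, the sequence $\pi_l(z)$ is decreasing and $\pi_l(z)\le Ce^{-\beta l^{1-\gamma}}$.*

*Proof.* Let $0\le\zeta-z_s\le2^{\gamma/2}\delta/\chi$. For $k\le L$ we have $qk^{-\gamma}\ge2^\gamma\delta/\chi$, and hence $\zeta/w_k\le1-\beta k^{-\gamma}$. So for $l\le L$ the sequence $\pi_l(\zeta)$ decreases and is at most $Ce^{-\beta l^{1-\gamma}}$.

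By dominated convergence, $R'(\zeta)\to\chi$ uniformly in this range of $\zeta$. Since $R(z_s)=\rho_s-O(\delta^\infty)$, the root $z$ lies in the range and $\varepsilon\sim\delta/\chi$. This gives $L\sim l_*/2$. $\square$

For $-1\le\lambda\le\sqrt\Gamma$ define

$$
\zeta_\lambda=z-\frac{\lambda\varepsilon}\Gamma,\qquad h_l^\lambda=J(\zeta_\lambda)\sum_{1\le k<l}\mu_k(\zeta_\lambda),\qquad \mathcal N_\lambda(t)=\sum_lh_l^\lambda c_l(t).
$$

Let $B(\xi)=\frac{\xi^{1-\gamma}}{1-\gamma}-\xi$. This function increases on $[0,1]$, decreases on $[1,\infty)$, and has $B(1)=\frac\gamma{1-\gamma}$.

**Lemma 5.2** (The barrier). *The following hold uniformly in $\lambda\in[-1,\sqrt\Gamma]$.*

1. *$\log\mu_l(\zeta_\lambda)=\Gamma\big(B(l/l_*)+o(1)\big)$ uniformly for $l\le3l_*$, and $\log J=-\Gamma(B(1)+o(1))$.*
2. *$J(\zeta_\lambda)=Je^{-\lambda(1+o(1))}$.*
3. *The number $h_l^\lambda\in[0,1]$ is non-increasing in $\lambda$. For fixed $\eta>0$, we have $h_l^\lambda=1-o(1)$ uniformly for $l\ge(1+\eta)l_*$.*

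*Proof.* Let $\zeta=\zeta_\lambda$, so that $\zeta-z_s\sim\varepsilon$. We have $\log\mu_l=-2\log\zeta+\sum_{k=2}^l\log(w_k/\zeta)$. For $k\le3l_*$,

$$
\log\frac{w_k}\zeta=\frac{qk^{-\gamma}-(\zeta-z_s)}{z_s}+O(k^{-2\gamma}).
$$

Summation gives the formula for $\log\mu_l$. For $l\ge2l_*$ we have $\mu_{l+1}/\mu_l\le1-\beta\varepsilon$. As $\log(1/\delta)=o(\Gamma)$, it follows that $\log J(\zeta)=-\Gamma(B(1)+o(1))$ and that

$$
\sum_{|l-l_*|\ge\eta l_*}l\,J(\zeta)\mu_l(\zeta)\to0\qquad\text{for every }\eta>0.
$$

This proves (1) and the second claim in (3). Since $\mu_l$ is proportional to $\zeta^{-l-1}$, it also gives

$$
\frac{d}{d\zeta}\log J(\zeta)=\frac1\zeta\sum_l(l+1)J(\zeta)\mu_l(\zeta)\sim\frac{l_*}{z_s}=\frac\Gamma\varepsilon,
$$

which is (2).

Finally, let $\lambda'>\lambda$. The ratio $\mu_k(\zeta_{\lambda'})/\mu_k(\zeta_\lambda)$ increases with $k$. The corresponding distribution functions therefore satisfy $h_l^{\lambda'}\le h_l^\lambda$. $\square$

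Every power of $\delta$ is $J^{o(1)}$, and $p\ge1$. Consequently

$$
T_0,\,T=J^{-\frac1{p+1}+o(1)},\qquad t_1=o(T_0),\qquad T_0=o(T),\qquad T=o(J^{-2/3}). \tag{5.4}
$$

Together with Lemmas 5.1 and 5.2, this proves (3.4).

Now apply (5.1) to $h^\lambda$. Using $w_l\mu_{l-1}=\zeta\mu_l$ and $\mu_1=\zeta^{-2}$, we obtain

$$
\dot{\mathcal N}_\lambda=J(\zeta_\lambda)\Big[\frac{c_1}{\zeta_\lambda}+(c_1-\zeta_\lambda)\sum_{l\ge1}a_l\mu_l(\zeta_\lambda)c_l\Big]. \tag{5.5}
$$

In particular,

$$
\dot{\mathcal N}_\lambda\le J(\zeta_\lambda)\ \text{ when }\Phi\ge\lambda,\qquad \dot{\mathcal N}_\lambda\ge J(\zeta_\lambda)\ \text{ when }\Phi\le\lambda. \tag{5.6}
$$

### 5.2 Estimates from the free energy

Define $Z(t)\in[0,z]$ by $R(Z(t))=\rho-m(t)$. Write $e(\zeta)=(Q_l\zeta^l)_{l\le L}$ and $\|x\|=\sum_{l\le L}l|x_l|$. Note that

$$
\|e(\zeta)-e(\zeta')\|=|R(\zeta)-R(\zeta')|\ge|\zeta-\zeta'|.
$$

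**Lemma 5.3.** *For all $t>0$,*

$$
(c_1-z)_+\le C\sqrt D,\qquad \|c-e(Z)\|\le CL^3\sqrt D. \tag{5.7}
$$

*Proof.* For the first bound, suppose $c_1>z$. Put $v_l=(c_l/(Q_lc_1^l))^{1/2}$, so that $v_1=1$. From the inequality $(x-x')\log(x/x')\ge4(\sqrt x-\sqrt{x'})^2$ we get

$$
D\ge4\sum_kc_1\pi_k(c_1)(v_k-v_{k+1})^2\ge4z\sum_k\pi_k(z)(v_k-v_{k+1})^2.
$$

Since $\pi_k(z)$ decreases for $k\le L$, the Cauchy–Schwarz inequality gives $|1-v_l|\le C(lD/\pi_l(z))^{1/2}$ for $l\le L$. Also $c_l\ge Q_lz^l(1-2|1-v_l|)$ and $Q_lz^l\le\pi_l(z)$. Hence

$$
\rho\ge c_1+\sum_{l=2}^Llc_l\ge(c_1-z)+R(z)-C\sqrt D\sum_{l\le L}l^{3/2}\pi_l(z)^{1/2}.
$$

The last sum is bounded by Lemma 5.1, and $R(z)=\rho$. This proves the first bound.

The second bound is trivial if $D>L^{-4}$, because its left side is at most $2\rho$. Otherwise, the first bound gives $c_1\le z+CL^{-2}\le w_L$. From $(x-x')^2\le\max\{x,x'\}(x-x')\log(x/x')$ we have $|j_l|\le C\sqrt D$.

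The numbers $d_l=a_lc_l-\pi_l(c_1)$ satisfy $d_1=0$ and $w_{l+1}d_{l+1}=c_1d_l-j_l$. Thus $|d_l|\le Cl\sqrt D$ for $l\le L$, and $\|c-e(c_1)\|\le CL^3\sqrt D$. We conclude by noting that

$$
\|e(c_1)-e(Z)\|=\Big|R(c_1)-\sum_{l\le L}lc_l\Big|\le\|c-e(c_1)\|. \qquad\square
$$

**Lemma 5.4.** *For every $\eta>0$ there is $t_0>0$, independent of $\delta$, such that $\int_{t_0}^\infty D\,dt\le\eta$ for all small $\delta$.*

*Proof.* It suffices to find $t_0$ with $H(c(t_0))\le\eta$ for small $\delta$. Suppose there is none. Since $H$ is monotone, there are then $\delta_k\to0$ for which $H(c(t))>\eta$ on $[0,k]$.

By the Arzelà–Ascoli theorem, a subsequence of these solutions converges componentwise, locally uniformly in time. The limit $\bar c$ solves (1.1), because the series $\sum_lj_l$ converges uniformly. By (5.2), its density is $\rho_s$. The continuity of $H$ gives $H(\bar c(t))\ge\eta$ for all $t$. But $H(\bar c(t))\to0$ as $t\to\infty$, by Proposition 3.1 and the same continuity. $\square$

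### 5.3 A bound on the number of large clusters

**Proposition 5.5.** *Uniformly in $t\ge0$,*

$$
\mathcal N_{-1}(t)\le J^{1-o(1)}(1+t),\qquad \sum_{l\ge L}c_l(t)\le J^{4/5}(1+t).
$$

*Proof.* Put $k=\lfloor l_*\rfloor$, $x_l=\log(w_l/z)$ and $V_l=\sum_{i=2}^{\min\{l,k\}}x_i$. Then

$$
e^{V_l}=\frac{\mu_{\min\{l,k\}}(z)}{\mu_1(z)}=\frac z{\pi_{\min\{l,k\}}(z)}.
$$

For $2\le l\le k$ the numbers $x_l$ decrease and lie in $[0,C]$. In particular $V_l\ge(l-1)x_l$.

For $\theta\in(0,1]$ let $\varphi_l=e^{\theta V_l}-1$ and $E_\theta=\rho+\sum_l\varphi_lc_l$. Note that $E_\theta\ge\sum_le^{\theta V_l}c_l$. We have $(\mathcal L\varphi)_1\le C$, and $(\mathcal L\varphi)_l=0$ for $l>k$. For $2\le l\le k$,

$$
\begin{aligned}
(\mathcal L\varphi)_l&\le a_le^{\theta V_l}\big[c_1(e^{\theta x_l}-1)-w_l(1-e^{-\theta x_l})\big]\\
&=a_le^{\theta V_l}\big(e^{\theta x_l}-1\big)\big(c_1-ze^{(1-\theta)x_l}\big).
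\end{aligned} \tag{5.8}
$$

Fix $\theta\in(0,1)$ and $\eta>0$, and take $t_0$ from Lemma 5.4.

**Step 1: times $t\le t_0$.** By (3.1), $e^{V_l}c_l(0)\le C$ for $l\le k$. For $l>k$,

$$
e^{V_l}c_l(0)\le C\prod_{i=k+1}^l\frac{z_s}{w_i}\le Ce^{-\beta(l-k)l^{-\gamma}}.
$$

Hence $E_1(0)\le Cl_*$.

Let $\vartheta(t)$ decrease linearly from $1$ to $\theta$ on $[0,t_0]$. With exponent $\vartheta$, the right side of (5.8) is at most $Cl^\alpha x_le^{\vartheta V_l}$. Since $\alpha<1$, for $2\le l\le k$ we have

$$
Cl^\alpha x_l+\dot\vartheta V_l\le x_l\big(Cl^\alpha-|\dot\vartheta|(l-1)\big)\le C(\theta,t_0).
$$

Thus $\frac d{dt}E_{\vartheta(t)}\le C+C(\theta,t_0)E_{\vartheta(t)}$. It follows that $E_\theta(t)\le E_{\vartheta(t)}(t)\le C(\theta,t_0)\,l_*$ on $[0,t_0]$.

**Step 2: times $t\ge t_0$.** The right side of (5.8) is positive only if $z(1-\theta)x_l<c_1-z$. It is therefore at most $C_\theta l_*^\alpha(c_1-z)_+^2e^{\theta V_l}$. By (1.3), $l_*^\alpha\le C\Gamma$. Using (5.7), we get

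$$
\dot E_\theta\le C+C_\theta\Gamma D\,E_\theta .
$$

Grönwall's lemma yields $E_\theta(t)\le C(\theta,t_0)\,l_*(1+t)e^{C_\theta\Gamma\eta}$. Here $\eta$ is arbitrary and $C_\theta$ does not depend on it. Hence

$$
\sum_le^{\theta V_l}c_l(t)\le J^{-o(1)}(1+t)\qquad\text{for all }t\ge0. \tag{5.9}
$$

**Step 3: conclusion.** For $i<l\le k$ we have $\mu_i(\zeta_{-1})\le\mu_i(z)\le\mu_l(z)$. So $h_l^{-1}\le CJl_*e^{V_l}$ for $l\le k$. For $l>k$ we have $e^{V_l}=J^{-1+o(1)}$. In both cases

$$
h_l^{-1}\le\min\{1,J^{1-o(1)}e^{V_l}\}\le J^{\theta-o(1)}e^{\theta V_l}.
$$

Since $\theta<1$ is arbitrary, (5.9) gives the first claim.

Next, $e^{V_L}=J^{-B(1/2)/B(1)+o(1)}$, and

$$
\frac{B(1/2)}{B(1)}=\frac12+\frac{2^\gamma-1}{2\gamma}\ge\frac{1+\log2}2>\frac45 .
$$

The second claim follows from (5.9) with $\theta$ close to $1$. $\square$

By Hölder's inequality, $\sum_{l\ge L}l^{1-\gamma}c_l\le\rho^{1-\gamma}(\sum_{l\ge L}c_l)^\gamma$. Also $\dot m=(L+1)j_L+\sum_{l>L}j_l$. Proposition 5.5 therefore gives

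$$
\sum_{l\ge L}l^{1-\gamma}c_l(t)=O(\delta^\infty),\qquad \dot m(t)=O(\delta^\infty),\qquad\text{uniformly for }t\le2J^{-2/3}. \tag{5.10}
$$

Combining these bounds and Proposition 5.5 with (5.2), (5.4) and Lemma 5.2(3), we find

$$
\sup_{t\le2t_1}m(t)=O(\delta^\infty),\qquad N(t_1)\le2\mathcal N_{-1}(t_1)=o(N_*). \tag{5.11}
$$

### 5.4 The small clusters are quasi-stationary

**Proposition 5.6.** *Uniformly for all $t\in[t_1,J^{-2/3}]$ such that $m(t)\le\delta$,*

$$
\Phi(t)=(1+o(1))\frac{\Gamma m(t)}\delta+o(1), \tag{5.12}
$$

$$
H(c(t))\le C(\delta-m(t))^2+o(\delta^2). \tag{5.13}
$$

*Proof.* Since $\int_0^\infty D\,dt\le C$, there are times $t_-\in[t-t_1,t]$ and $t_+\in[t+1,t+1+t_1]$ at which $D\le CL^{-60}$. By (5.10), $m$ varies by $O(\delta^\infty)$ on $[t_-,t_+]$. Hence (5.7) gives

$$
\|c(t_\pm)-e(Z(t))\|\le CL^{-27}.
$$

Let $H_L(\zeta)$ be the sum of the first $L$ terms of $H$, evaluated at $e(\zeta)$. As a function of $c_l\in[0,\rho]$, the $l$-th term of $H$ is $\frac12$-Hölder with constant $Cl$. The terms with $l>L$ sum to $O(\delta^\infty)$, by (5.3) and (5.10). Therefore

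$$
H(c(t_\pm))=H_L(Z(t))+O(L^{-11}). \tag{5.14}
$$

It follows that $\int_t^{t+1}D\,ds\le H(c(t_-))-H(c(t_+))\le CL^{-11}$. Using (5.7) and (5.10) again, we obtain

$$
\int_t^{t+1}|c_1(s)-Z(t)|^2\,ds\le CL^{-5}.
$$

Since $|\dot c_1|\le C$, this implies $|c_1(t)-Z(t)|^3\le CL^{-5}$. As $\varepsilon/\Gamma=z_s/l_*$, we conclude that $c_1(t)-Z(t)=o(\varepsilon/\Gamma)$.

If $m(t)\le\delta$, then $Z(t)\in[z_s,z]$. Lemma 5.1 gives $z-Z(t)=(1+o(1))\,m(t)\,\varepsilon/\delta$, which proves (5.12).

Finally, $H_L(z_s)=0$ and $H_L'(\zeta)=R'(\zeta)\log(\zeta/z_s)$. So $H_L(Z)\le C(Z-z_s)^2$. Moreover, $Z-z_s\le R(Z)-R(z_s)=\delta-m+O(\delta^\infty)$. Now (5.13) follows from $H(c(t))\le H(c(t_-))$ and (5.14). $\square$

## 6 The outer region and the proofs of the main results

Fix $\omega\in(0,1)$. Let $t_2$ be the largest time in $[0,J^{-2/3}]$ such that $m\le(1-\omega)\delta$ on $[0,t_2]$. By (5.11), $t_2>t_1$. By (5.12),

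$$
\Phi\ge-\tfrac12,\qquad \tfrac12\omega\varepsilon\le c_1-z_s\le2\varepsilon\qquad\text{on }[t_1,t_2]. \tag{6.1}
$$

Constants in this section may depend on $\omega$.

### 6.1 The transport approximation

Let $\Lambda=\lceil l_*^2\rceil$, and define

$$
\kappa_l=\min\{1,(l/\Lambda-1)_+\},\qquad r_l=\sum_{1\le k<l}\frac{\kappa_k}{a_k},
$$

$$
K(t)=\sum_l\kappa_lc_l(t),\qquad S(t)=\int_{t_1}^t(c_1(s)-z_s)\,ds.
$$

The function $K\le N$ is a smoothed count of the clusters larger than $\Lambda$. In the coordinate $r_l$, large clusters move with speed approximately $S'$. Comparing the sum with an integral gives

$$
0\le p\,l^{1/p}-r_l\le C\Lambda. \tag{6.2}
$$

**Lemma 6.1.** *Let $F\in C_c^\infty((0,\infty))$ or $F(\xi)=\xi^p$, and fix $M\ge1$. Suppose that $t\in[t_1,t_2]$, that $N\le MN_*$ on $[t_1,t]$, and that $Y\ge\varepsilon\max\{t,T_0\}/M$. Then, uniformly in $t$ and $Y$,*

$$
\sum_lF\Big(\frac{r_l}Y\Big)c_l(t)=\int_{t_1}^tF'\Big(\frac{S(t)-S(s)}Y\Big)K(s)\frac{S'(s)}Y\,ds+o(N_*), \tag{6.3}
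$$

$$
m(t)=p^{-p}\int_{t_1}^tp\,\big(S(t)-S(s)\big)^{p-1}K(s)S'(s)\,ds+o(N_*Y^p). \tag{6.4}
$$

*Proof.* By (5.4) and (3.2), we have $1/Y=O(\delta^\infty)$ and $N_*Y^p\ge\beta\delta/\Gamma$.

Put $\xi_l=r_l/Y$ and $u(s)=(S(t)-S(s))/Y\in[0,2M]$. We use the test function

$$
\varphi_l(s)=F(\xi_l+u(s))-F(u(s)).
$$

It vanishes for $l\le\Lambda+1$. Since $r_l^{p-1}\le Cl^\alpha$, its increments are bounded and $\partial_s\varphi_l=O(l^\alpha)$. So (5.1) applies, with the additional term $\sum_lc_l\,\partial_s\varphi_l$.

Let $l>\Lambda$. By the mean value theorem there are points $\xi^\pm$ within $1/Y$ of $\xi_l+u$ such that

$$
(\mathcal L\varphi)_l=\frac1Y\Big[c_1\kappa_lF'(\xi^+)-w_l\frac{a_l}{a_{l-1}}\kappa_{l-1}F'(\xi^-)\Big].
$$

Here $w_l\frac{a_l}{a_{l-1}}\kappa_{l-1}=z_s\kappa_l+O(\Lambda^{-\gamma})$, and $\Lambda^{-\gamma}\le C\varepsilon^2$. On a unit neighbourhood of any point $\xi$, the function $F'$ has Hölder norm at most $C(1+\xi^p)$, with a fixed positive exponent. Therefore

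$$
(\mathcal L\varphi)_l=\frac{S'}Y\kappa_lF'(\xi_l+u)+o\Big(\frac\varepsilon Y\Big)(1+\xi_l^p).
$$

Next, $\partial_s\varphi_l=-\frac{S'}Y[F'(\xi_l+u)-F'(u)]$. If $\kappa_l<1$, then $\xi_l\le2\Lambda/Y$, and the bracket is $o(1)$. Adding the two expressions, we get for every $l$

$$
\partial_s\varphi_l+(\mathcal L\varphi)_l=\frac{S'}Y\kappa_lF'(u)+o\Big(\frac\varepsilon Y\Big)(1+\xi_l^p)\mathbf 1_{l>\Lambda}.
$$

Multiply by $c_l$, sum over $l$, and integrate over $[t_1,t]$. By (5.11), the term at time $t_1$ is at most $CN(t_1)+Cm(t_1)/Y^p=o(N_*)$ in absolute value. Since $\varepsilon t/Y\le M$, we obtain (6.3) with the error $o(N_*+P)$, where

$$
P=\sup_{t_1\le s\le t}\sum_l\xi_l^pc_l(s)<\infty .
$$

Apply this with $F(\xi)=\xi^p$ at all times up to $t$. The result is $P\le CN_*+o(P)$. Hence $P\le CN_*$, and (6.3) follows.

By (6.2), $|(r_l/p)^p-l|\le C\Lambda l^\alpha$. So (5.10) gives $m=\sum_l(r_l/p)^pc_l+O(\delta^\infty)$. Thus (6.4) is the case $F(\xi)=\xi^p$ of (6.3). $\square$

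We will also use the test functions $\psi_l^k=(1-e^{-(l-k)/\Lambda})_+$, for integers $k\ge2$. Their increments $g_l=\psi_{l+1}^k-\psi_l^k$ vanish for $l<k$ and satisfy $g_{l-1}\le e^{1/\Lambda}g_l$. Hence

$$
(\mathcal L\psi^k)_l\ge a_l\,g_l\,\big(c_1-e^{1/\Lambda}w_k\big). \tag{6.5}
$$

### 6.2 The nucleation stage

*Proof of Theorem 3.4.* Fix $\tau_0>0$.

**Step 1: a priori bounds.** By (5.6) and (6.1), $\dot{\mathcal N}_{-1}\le J(\zeta_{-1})\le3J$ on $[t_1,t_2]$. Together with (5.11) and Lemma 5.2(3), this gives

$$
K(t)\le N(t)\le(1+o(1))\mathcal N_{-1}(t),\qquad \mathcal N_{-1}(t)\le o(N_*)+3Jt. \tag{6.6}
$$

So Lemma 6.1 applies with $Y=\varepsilon T_0$, for $t\le\min\{t_2,\tau_0T_0\}$. It shows that $m\le C\delta/\Gamma$ there. In view of (5.4), this forces $t_2>\tau_0T_0$.

By (5.12), $\Phi$ is bounded on $[t_1,\tau_0T_0]$. Hence $S'=\varepsilon(1+o(1))$ on this interval. From (6.4), (3.2) and (5.12) we obtain, uniformly for $t_1/T_0\le\tau\le\tau_0$,

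$$
\Phi(\tau T_0)=\int_{t_1/T_0}^\tau p(\tau-s)^{p-1}\frac{K(sT_0)}{N_*}\,ds+o(1). \tag{6.7}
$$

**Step 2: intermediate sizes are negligible.** We claim that for every fixed $\lambda\ge-1$,

$$
\int_{t_1}^{\tau_0T_0}|\mathcal N_\lambda-K|\,dt=o(T_0N_*). \tag{6.8}
$$

Choose $\eta\in(0,1)$ such that $B(1)-B(1+\eta)<B(1)/(p+1)$, and let $k=\lceil(1+\eta)l_*\rceil$. By Lemma 5.2(3) and (6.6),

$$
|\mathcal N_\lambda-K|\le\sum_{l<k}h_l^{-1}c_l+\sum_{k\le l\le2\Lambda}c_l+o(N_*).
$$

For the first sum, integrate (5.5) with $\lambda=-1$. Since $c_1-\zeta_{-1}\le-\varepsilon/(2\Gamma)$ by (6.1), and $\mathcal N_{-1}\ge0$, we get

$$
\int_{t_1}^{\tau_0T_0}\sum_lJ(\zeta_{-1})\mu_l(\zeta_{-1})\,c_l\,dt\le Cl_*N_*.
$$

For $l<k$, Lemma 5.2(1) gives

$$
\frac{h_l^{-1}}{J(\zeta_{-1})\mu_l(\zeta_{-1})}=\sum_{i<l}\frac{\mu_i(\zeta_{-1})}{\mu_l(\zeta_{-1})}\le e^{\Gamma(B(1)-B(1+\eta)+o(1))}=o(T_0/l_*).
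$$

The last equality follows from (5.4) and the choice of $\eta$. So the first sum contributes $o(T_0N_*)$ to (6.8).

For the second sum we use (6.5). We have $w_k-z_s\le(1+\eta)^{-\gamma}\varepsilon$, $c_1-z_s\sim\varepsilon$ and $1/\Lambda=o(\varepsilon)$. Hence $c_1-e^{1/\Lambda}w_k\ge\beta\varepsilon$, and

$$
\frac d{dt}\sum_l\psi_l^kc_l\ge\frac{\beta\varepsilon}\Lambda\sum_{k\le l\le2\Lambda}c_l .
$$

Moreover, $0\le\sum_l\psi_l^kc_l\le2\mathcal N_{-1}\le CN_*$. The second sum therefore contributes at most $C\Lambda N_*/\varepsilon=o(T_0N_*)$. This proves (6.8).

**Step 3: the limit equation.** Take any sequence $\delta\to0$. By (6.6), along a subsequence the functions $K(\tau T_0)/N_*$, extended by zero to $\tau<t_1/T_0$, converge weakly-$*$ in $L^\infty(0,\tau_0)$. The limit $\bar n$ satisfies $0\le\bar n(\tau)\le3\tau$.

The integrals in (6.7) are uniformly Lipschitz in $\tau$. So $\Phi(\tau T_0)$ converges uniformly to

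$$
\bar\phi(\tau)=\int_0^\tau p(\tau-s)^{p-1}\bar n(s)\,ds. \tag{6.9}
$$

By (6.8), $\mathcal N_\lambda(\tau T_0)/N_*$ also converges weakly to $\bar n$, for every fixed $\lambda\ge-1$.

Let $\tau\in(0,\tau_0)$ and $-1\le\lambda<\bar\phi(\tau)<\lambda'$. For small $\delta$ we have $\lambda<\Phi(\,\cdot\,T_0)<\lambda'$ on a fixed neighbourhood of $\tau$. By (5.6) and Lemma 5.2(2),

$$
e^{-\lambda'}\le\bar n'\le e^{-\lambda}
$$

on that neighbourhood, in the sense of distributions. Thus $\bar n'=e^{-\bar\phi}$.

Since $\bar n(0)=0$, an integration by parts turns (6.9) into (2.2). By uniqueness, $\bar\phi=\phi$ and $\bar n=n$. So the whole family converges, and (3.6) holds.

**Step 4: the size distribution.** The functions $\tau\mapsto\mathcal N_{-1}(\tau T_0)/N_*-3\tau$ are non-increasing. They converge weakly to the continuous function $n(\tau)-3\tau$, and they are $o(1)$ at $\tau=t_1/T_0$. Monotonicity turns weak convergence into uniform convergence away from the right endpoint. As $\tau_0$ is arbitrary,

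$$
\mathcal N_{-1}(t)=\big(n(t/T_0)+o(1)\big)N_*\qquad\text{uniformly on }[t_1,\tau_0T_0]. \tag{6.10}
$$

For $F\in C_c^\infty((0,\infty))$, (6.2) and (6.3) show that the left side of (3.7) tends to

$$
\int_0^\tau F'(\tau-s)\,n(s)\,ds=\int_0^\tau F(\xi)\,e^{-\phi(\tau-\xi)}\,d\xi .
$$

The limit measure has total mass $n(\tau)$. By (6.6) and (6.10), the approximating measures have total mass at most $n(\tau)+o(1)$. The convergence therefore extends to all bounded continuous $F$. $\square$

### 6.3 The growth stage

*Proof of Theorem 3.3.* We proved (3.4) in Section 5.1. Fix $\tau_*>0$, and choose $\omega$ such that $y(\tau_*)^p<1-\omega$.

**Step 1: droplets do not evaporate.** We have $e^{1/\Lambda}w_{2\Lambda}=z_s+O(\varepsilon^2)$. By (6.1) and (6.5), the sum $\sum_l\psi_l^{2\Lambda}c_l$ is non-decreasing on $[t_1,t_2]$. It is bounded above by $K$. By (3.7), at time $\tau_0T_0$ it is at least $(n(\tau_0)-o(1))N_*$. So for every fixed $\tau_0>0$,

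$$
K(t)\ge\big(n(\tau_0)-o(1)\big)N_*\qquad\text{on }[\tau_0T_0,t_2]. \tag{6.11}
$$

**Step 2: nucleation has stopped.** Let $t_3\le t_2$ be the largest time such that $N\le(I+1)N_*$ on $[t_1,t_3]$. By (6.6) and (6.10), $t_3/T_0\to\infty$.

For $2T_0\le t\le t_3$, use (6.4) with $Y=\varepsilon t$. Together with (6.1), and (6.11) for $\tau_0=1$, it gives $m(t)\ge\beta N_*(\varepsilon t)^p$. By (3.2) and (5.12) there is $\beta_0>0$ such that

$$
\Phi(t)\ge\beta_0\,t/T_0\qquad\text{on }[2T_0,t_3].
$$

Since $\Phi\le\Gamma$ by (6.1), this also shows that $t_3\le C\Gamma T_0$.

Let $\tau_0\ge2$ be an integer. For integers $i\ge\tau_0$ put $\lambda_i=\min\{\beta_0i,\sqrt\Gamma\}$. On $[iT_0,(i+1)T_0]\cap[0,t_3]$ we have $\Phi\ge\lambda_i$. There $\dot{\mathcal N}_{\lambda_i}\le Je^{-\lambda_i/2}$, by (5.6) and Lemma 5.2(2). By Lemma 5.2(3),

$$
(1-o(1))N\le\mathcal N_{\lambda_{i+1}}\le\mathcal N_{\lambda_i}\le\mathcal N_{-1}.
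$$

Summing over the intervals and using (6.10), we find for $\tau_0T_0\le t\le t_3$ that

$$
(1-o(1))\frac{N(t)}{N_*}\le\frac{\mathcal N_{-1}(\tau_0T_0)}{N_*}+\sum_{\tau_0\le i\le C\Gamma}e^{-\lambda_i/2}\le I+Ce^{-\beta_0\tau_0/2}+o(1).
$$

Here $\tau_0$ is arbitrary, and $C$ and $\beta_0$ do not depend on it. Together with (6.6) and (6.10), this gives $N\le(I+o(1))N_*$ on $[t_1,t_3]$. By continuity, $t_3=t_2$. Combining this bound with (6.11) for arbitrary $\tau_0$, we conclude that

$$
K(t),\,N(t)=(I+o(1))N_*\qquad\text{uniformly for }\sqrt{T_0T}\le t\le t_2. \tag{6.12}
$$

**Step 3: the limit equation.** Put $y_\delta(\tau)=S(\tau T)/(\varepsilon T)$. Apply Lemma 6.1 with $Y=\varepsilon T$, for $t=\tau T\in[t_1,\min\{t_2,\tau_*T\}]$. The times $s\le\sqrt{T_0T}=o(T)$ contribute only to the error terms. So (6.12) and (3.2) give, uniformly in $\tau$,

$$
\frac1{IN_*}\sum_lF\Big(\frac{r_l}{\varepsilon T}\Big)c_l(\tau T)=F(y_\delta(\tau))+o(1),\qquad \frac{m(\tau T)}\delta=y_\delta(\tau)^p+o(1). \tag{6.13}
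$$

By (5.12),

$$
y_\delta'(\tau)=\frac{c_1(\tau T)-z_s}\varepsilon=1-\frac{\Phi(\tau T)}\Gamma=1-y_\delta(\tau)^p+o(1),\qquad y_\delta(t_1/T)=0.
$$

Grönwall's lemma shows that $y_\delta-y\to0$ uniformly. By the choice of $\omega$, it follows that $m<(1-\omega)\delta$ up to and including the time $\min\{t_2,\tau_*T\}$. In view of (5.4), this forces $t_2>\tau_*T$. We have proved (3.3) with the supremum restricted to $[t_1,\tau_*T]$.

By (3.2), $p\,l^{1/p}/(\varepsilon T)=(l/X)^{1/p}$. Hence (6.2) and (6.13) give the vague convergence on $(0,\infty)$ of the measures in (3.5), for $0<\tau\le\tau_*$. Their total mass tends to $1$ by (6.12). Since $\tau_*$ is arbitrary, this proves (3.5).

**Step 4: the supersaturation does not return.** The first term of $H$ is at least $\beta(c_1-z_s)^2$. For $t\ge\tau_*T$, the monotonicity of $H$, (5.13) and (6.13) give

$$
\beta\,(c_1(t)-z_s)^2\le H(c(\tau_*T))\le C\delta^2\big(1-y(\tau_*)^p\big)^2+o(\delta^2).
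$$

These constants $\beta$ and $C$ depend neither on $\omega$ nor on $\tau_*$. The upper limit of the supremum in (3.3) is therefore at most $C(1-y(\tau_*)^p)$. Letting $\tau_*\to\infty$ completes the proof. $\square$
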